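\documentclass{amsart}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{innerT}{Theorem}
\newenvironment{customTheorem}[1]{\renewcommand\theinnerT{#1}\innerT}{\endinnerT}
\newtheorem{innerC}{Corollary}
\newenvironment{customCorollary}[1]{\renewcommand\theinnerC{#1}\innerC}{\endinnerC}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\Sin}{S_{\mathrm{in}}}
\newcommand{\Sout}{S_{\mathrm{out}}}

\title[Mode stability for all Klein--Gordon masses]{A sharp criterion for mode stability\\ at all Klein--Gordon masses on Kerr--de~Sitter}
\author{Claude}
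\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the equation $\Box\psi-\mu^2\psi=0$ on subextremal Kerr--de~Sitter and ask which black holes are mode stable for every mass $\mu$. The answer is given by a condition on timelike geodesics. Call a superradiant bound equatorial orbit \emph{amplifying} if its tunnelling action to the event horizon is smaller than its tunnelling action to the cosmological horizon. For $|a|\le 0.9M$ and any cosmological constant $\Lambda$, we prove that mode stability holds for all masses if and only if there is no amplifying orbit. In the full subextremal range, the same condition decides whether all large masses are stable or all large masses have exponentially growing modes. In particular, and in contrast with Kerr, an explicit open set of rotating black holes is stable against scalar fields of every mass.

The proof combines a convexity property of Carter's radial potential with an exact monodromy identity, which relates a real mode in the exterior to a potential barrier around $r=0$.
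\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Kerr--de~Sitter metric with parameters $(a,M,l)$, where $l^2=3/\Lambda$, is
\[
g=-\frac{\Delta}{\varrho^2}\Big(dt-\frac{a\sin^2\theta}{\Xi}d\varphi\Big)^2+\varrho^2\Big(\frac{dr^2}{\Delta}+\frac{d\theta^2}{\Delta_\theta}\Big)+\frac{\Delta_\theta\sin^2\theta}{\varrho^2}\Big(a\,dt-\frac{r^2+a^2}{\Xi}d\varphi\Big)^2 .
\]
Here $\varrho^2=r^2+a^2\cos^2\theta$, $\Xi=1+a^2/l^2$, $\Delta_\theta=1+a^2\cos^2\theta/l^2$ and
\[
\Delta=(r^2+a^2)(1-r^2/l^2)-2Mr .
\]
The black hole is subextremal if $\Delta$ has four distinct real roots $r_n<0\le r_-<r_+<r_c$. The event horizon is at $r_+$ and the cosmological horizon is at $r_c$. Reversing $\varphi$ if necessary, we take $a\ge0$. We study
\begin{equation}\label{KG}
\Box_g\psi-\mu^2\psi=0,\qquad \mu\ge0 .
\end{equation}

Mavrogiannis~\cite{M1,M2} proved Morawetz estimates, relatively non-degenerate integrated estimates and exponential decay for~\eqref{KG}, for any mass, under a hypothesis~(MS). It requires that there be no real modes along a curve of parameters joining the black hole to Schwarzschild--de~Sitter. He verified (MS) for $|a|$ below a threshold depending on $\mu$, and expected mode stability to fail for some masses. This leaves the question of which black holes are actually unstable to a massive field. We answer it completely for $|a|\le0.9M$, and for large masses in the full subextremal range.

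\subsection{Previous works}

On Kerr, the massless equation is mode stable~\cite{Whiting,SR2}. Massive fields instead produce the `black hole bomb', predicted in~\cite{ZE,Det}. Shlapentokh-Rothman~\cite{SR1} proved that every rotating subextremal Kerr black hole has growing modes for suitable masses.

For $\Lambda>0$, Petersen--Vasy~\cite{PV}, extending~\cite{Vasy}, reduced exponential decay to mode stability. Mode stability at a fixed mass was proved for very slow rotation by Dyatlov~\cite{Dy} and for very small $\Lambda M^2$ by Hintz~\cite{H1}. In both cases the smallness depends on $\mu^2/\Lambda$. Casals--Teixeira da Costa~\cite{CT} excluded part of the superradiant range at the conformal mass. Besset--H\"afner~\cite{BH} constructed growing modes for charged fields on Kerr--Newman--de~Sitter by a perturbation argument.

The closest work is that of Hintz~\cite{H2}, who proved mode stability on all subextremal black holes for $0\le\mu^2\le\sqrt2\,\Lambda$. He remarks that this bound is not sharp, and that some restriction on the mass should be necessary. To our knowledge, no rotating Kerr--de~Sitter black hole was known to be mode stable for all masses.

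\subsection{Amplifying orbits}

An equatorial timelike geodesic with energy $E$ and angular momentum $L$ satisfies $r^4\dot r^2=\widehat Q(r)$, where
\begin{equation}\label{Qhat}
\widehat Q(r)=\big(E(r^2+a^2)-a\Xi L\big)^2-\Delta\big((\Xi L-aE)^2+r^2\big).
\end{equation}

\begin{definition}\label{def:orbit}
The pair $(E,L)$ is a \emph{superradiant bound orbit} if
\[
\frac{a\Xi}{r_c^2+a^2}\,L<E<\frac{a\Xi}{r_+^2+a^2}\,L
\]
and $\widehat Q$ has four roots $\rho_3\le\rho_4\le\rho_5\le\rho_6$ in $(r_+,r_c)$. The orbit is \emph{amplifying} if moreover $\Sin<\Sout$, where
\[
\Sin=\int_{\rho_3}^{\rho_4}\frac{\sqrt{-\widehat Q}}{\Delta}\,dr,\qquad \Sout=\int_{\rho_5}^{\rho_6}\frac{\sqrt{-\widehat Q}}{\Delta}\,dr .
\]
\end{definition}

The particle moves in $[\rho_4,\rho_5]$, and the orbit is circular if $\rho_4=\rho_5$. A wave following the orbit gains energy by tunnelling to the event horizon, and loses energy by tunnelling to the cosmological horizon. On an amplifying orbit the gain is the larger effect.

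\subsection{The rough version of the main Theorems}

\begin{customTheorem}{1}[rough version]
A subextremal black hole with $|a|\le0.9M$ is mode stable for every mass $\mu\ge0$ if and only if it has no amplifying orbit.
\end{customTheorem}

\begin{customTheorem}{2}[rough version]
A subextremal black hole without amplifying orbits is mode stable for all large masses. One with an amplifying orbit has a growing mode for every large mass.
\end{customTheorem}

Both cases occur. Every mass is stable if $|a|/M\le\min\{0.9,(\Lambda M^2)^{1/6}\}$, see Theorem~\ref{T3}. Amplifying orbits exist if $0<|a|<M$ and $\Lambda$ is small enough, see Corollary~\ref{C2}. Theorem~\ref{T3} also gives an independent proof of the mode stability of~\cite{H2}, in the larger range $\mu^2\le3\Lambda$.

\begin{remark}
We do not prove Theorem~\ref{T1} in the full subextremal range. For a black hole with $r_->\frac25r_+$ which has no amplifying orbit and is not covered by Theorem~\ref{T3}(ii), a bounded interval of masses remains undecided.
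\end{remark}

\subsection{The main ideas}

The criterion is semiclassical, but Theorem~\ref{T1} concerns every mass and every azimuthal number. Its proof therefore cannot rely on a large parameter. It has three steps.

First, a real superradiant mode is a wave which crosses the radial potential without reflection. This is impossible if the potential has a single barrier and the local wavelength is convex on both sides of it. Convexity can be read off from the roots of a sextic, and it holds outside a set of \emph{exceptional} frequencies (Section~\ref{sec:ode}). Hintz~\cite{H2} also propagates the sign of $\Re(\bar uu')$ inwards from both horizons, with different currents. Monotonicity of the modulus under sign conditions on the potential goes back to Hartman~\cite{Hart}.

Second, for exceptional frequencies we continue the mode to complex $r$. Its monodromies around $r_+$ and $r_c$ commute. This gives an exact formula for the transmission across a third barrier, which lies around $r=0$, and a contour integral shows that the same barrier determines $\Sout-\Sin$ (Section~\ref{sec:mon}). For the relation between monodromy traces and scattering coefficients, see~\cite{CLMR,NC}.

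Third, our bound for the action of this barrier loses a constant. The loss is recovered from the uncertainty principle in $\theta$, which keeps the angular eigenvalue strictly above its value on equatorial geodesics (Lemmata~\ref{lem:ang} and~\ref{lem:gain}).

The growing modes of Section~\ref{sec:grow} are shape resonances, in the spirit of~\cite{ZE,HS}.

\section{Preliminaries}

\subsection{The subextremal parameters}

By scaling we set $l=1$, so that $\Lambda=3$, except in the statements of Section~\ref{sec:main} and the proof of Corollary~\ref{C2}. Put $\alpha=1-a^2$ and $y=r_-/r_+$. The coefficients of $\Delta$ give
\begin{equation}\label{vieta}
\begin{gathered}
|r_n|=r_c+r_++r_-,\qquad \alpha=r_c|r_n|+r_+^2+r_+r_-+r_-^2,\\
a^2=r_+r_-r_c|r_n|,\qquad 2M=(r_++r_-)(r_c|r_n|+r_+r_-).
\end{gathered}
\end{equation}
Hence $r_c|r_n|<\alpha\le1$, $a^2\le\alpha r_+r_-$, $a^2\le\frac1{12}$ and $2M\le r_++r_-$.

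\subsection{Carter's separation}

For functions of $r$, a prime denotes $d/dr$. We use the tortoise coordinate $x$ with $dx=dr/|\Delta|$. Let $\xi=\cos\theta$ and $X=(1-\xi^2)(1+a^2\xi^2)$. The function $\psi=e^{-i\omega t+im\varphi}u(r)\Theta(\xi)$ solves~\eqref{KG} if
\begin{align}
-(X\Theta_\xi)_\xi+V\Theta&=\lambda\Theta, & V&=\frac{(\Xi m-a\omega(1-\xi^2))^2}{X}+\mu^2a^2\xi^2,\label{ang}\\
u_{xx}+Qu&=0, & Q&=K^2-\Delta(\lambda+\mu^2r^2),\label{rad}
\end{align}
where $K=\omega(r^2+a^2)-a\Xi m$.

\begin{definition}
A solution $u\not\equiv0$ of~\eqref{rad} on $(r_+,r_c)$ is \emph{outgoing} if $|r-r_j|^{iK(r_j)/|\Delta'(r_j)|}u$ is smooth up to $r_j$ for $j=+,c$. We call $\psi\not\equiv0$ a \emph{mode} if $u$ is outgoing and $e^{im\varphi}\Theta$ is smooth on $\mathbb S^2$. The black hole is \emph{mode stable at mass $\mu$} if there are no modes with $\Im\omega\ge0$, apart from the constants when $\mu=0$.
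\end{definition}

By complex conjugation we may assume $m\ge0$.

\subsection{The superradiant frequencies}\label{sec:SF}

Set
\[
Y=\Re(\bar uu_x),\qquad J=\Im(\bar uu_x).
\]
Let $\omega$ be real and $\lambda\ge0$. Then $J$ is constant, and for an outgoing solution
\[
J=-K(r_+)|u|^2(r_+)=K(r_c)|u|^2(r_c).
\]
Both limits of $|u|^2$ are nonzero, by Frobenius theory. So either $K(r_+)K(r_c)<0$ or $\omega=am=0$. In the second case $\int\big(\Delta|u'|^2+(\lambda+\mu^2r^2)|u|^2\big)dr=0$, which leaves only constants with $\lambda=\mu=0$.

In the first case $(\omega,m)$ is \emph{superradiant}. Then $a>0$, $m\ge1$, and for some $s\in(r_+,r_c)$
\[
\omega=\frac{a\Xi m}{s^2+a^2},\qquad K=\omega(r^2-s^2).
\]
For such frequencies we define
\[
\lambda_0=(\Xi m-a\omega)^2=\frac{\omega^2s^4}{a^2},\qquad k=\sqrt{\alpha\lambda_0+2\omega^2s^2},\qquad \kappa_j=\Big|\frac{K(r_j)}{\Delta'(r_j)}\Big|>0,
\]
with $j\in\{n,-,+,c\}$. If $\mu>0$ and $\lambda=\lambda_0$, then $Q=\mu^2\widehat Q$ with $(E,L)=(\omega,m)/\mu$. The residues of $K/\Delta$ sum to zero, so
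\begin{equation}\label{sum}
\kappa_n+\kappa_-=\kappa_++\kappa_c .
\end{equation}
A \emph{Frobenius solution at $r_j$} is a solution of the form $|r-r_j|^{\pm i\kappa_j}$ times a function which is analytic and nonzero at $r_j$.

\begin{lemma}\label{lem:ang}
For superradiant $(\omega,m)$, every eigenvalue of~\eqref{ang} satisfies $\lambda\ge\lambda_0+k$. Moreover $\lambda_0\ge\frac14$ and $k^2\ge\frac34$. If $y\le\frac25$, then $k^2\ge\frac{45}{49}$.
\end{lemma}

\begin{proof}
Since $X\le1-\alpha\xi^2$, we have $(\sqrt{\lambda_0}+a\omega\xi^2)^2-\lambda_0X\ge k^2\xi^2$. Thus $V\ge\lambda_0+k^2\xi^2/X$. As $\Theta(\pm1)=0$,
\[
0\le\int X\Big|\Theta_\xi+\frac{k\xi}{X}\Theta\Big|^2=\int X|\Theta_\xi|^2+\Big(\frac{k^2\xi^2}{X}-k\Big)|\Theta|^2\le(\lambda-\lambda_0-k)\int|\Theta|^2 .
\]
Put $\eta=a^2/s^2\le y<1$. Then $\lambda_0=\Xi^2m^2/(1+\eta)^2$ and $k^2=\lambda_0(\alpha+2\eta)\ge(1+2\eta)/(1+\eta)^2$, because $\Xi^2\alpha\ge1$.
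\end{proof}

\subsection{The fixed frequency currents}

For real $Q$ we have $Y_x=|u_x|^2-Q|u|^2$. Where $Q>0$, define
\[
F=Q^{-1/2},\qquad H=F\big(|u_x|^2+Q|u|^2\big)-F_xY .
\]
Differentiation and the identity $|u|^2|u_x|^2=Y^2+J^2$ give
\begin{equation}\label{H}
H_x=-F_{xx}Y,\qquad H+F_xY\ge2\sqrt{Y^2+J^2}.
\end{equation}

\begin{lemma}\label{lem:cur}
Let $Q$ be real and $J\ne0$.
\begin{enumerate}
\item[(a)] If $Q\le0$ on $[x_1,x_2]$, then $\operatorname{arsinh}(Y/|J|)$ increases there by at least $2\int_{x_1}^{x_2}\sqrt{-Q}\,dx$.
\item[(b)] Let $Q>0$ and $F_{xx}\ge0$ on $[x_1,x_2)$. If a constant $Y_0<Y(x_1)$ satisfies $(H+F_xY_0)(x_1)<2\sqrt{Y_0^2+J^2}$, then $Y>Y_0$ on $[x_1,x_2)$.
\item[(c)] Let $Q>0$ and $F_{xx}\ge0$ on an interval with endpoint $r_j$. Then the modulus of a Frobenius solution at $r_j$ is nondecreasing there, in the direction away from $r_j$.
\end{enumerate}
\end{lemma}

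\begin{proof}
Part (a) follows from $Y_x\ge2\sqrt{-Q}\sqrt{Y^2+J^2}$. For (b), we have $(H+F_xY_0)_x=-F_{xx}(Y-Y_0)\le0$ up to the first point where $Y=Y_0$. At such a point the inequality in~\eqref{H} would fail. For (c), orient $x$ so that $r_j$ corresponds to $x=-\infty$. There $Y\to0$, $F_x\to0$ and $H\to2|J|$, so (b) applies for every $Y_0<0$.
\end{proof}

To test convexity, write $P=Q'/Q$, $D=\Delta'/\Delta$ and $G=P-D$. Then
\begin{equation}\label{E}
F_{xx}=-\tfrac12\Delta^2F\,\mathcal E,\qquad \mathcal E:=P'+DP-\tfrac12P^2=D'+\tfrac12D^2+G'-\tfrac12G^2 .
\end{equation}

\begin{lemma}\label{lem:sub}
Suppose that $\Delta>0$, $Q>0$, $\mathcal E\le0$ and $G'\le2G^2$ on an interval. Let $f\ge0$, $f''\ge0$ and $f'G\le0$ there. Then $Q-\Delta f$ also satisfies $\mathcal E\le0$ wherever it is positive.
\end{lemma}

\begin{proof}
Let $q=Q/\Delta$ and $w=q/(q-f)\ge1$. The new value of $G'-\frac12G^2$ is
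\[
\frac{q''-f''}{q-f}-\frac32\Big(\frac{q'-f'}{q-f}\Big)^2\le w(G'+G^2)-\frac32w^2G^2 .
\]
The right side is nonincreasing in $w\ge1$, and it equals the old value at $w=1$.
\end{proof}

\section{The main Theorems}\label{sec:main}

Throughout this Section, $(a,M,l)$ is subextremal.

\begin{customTheorem}{1}[detailed version]\label{T1}
Let $r_-\le\frac25r_+$, which holds whenever $|a|\le0.9M$. Then the following are equivalent.
\begin{enumerate}
\item[(i)] The black hole is mode stable at every mass $\mu\ge0$.
\item[(ii)] The black hole has no amplifying orbit.
\end{enumerate}
\end{customTheorem}

\begin{customTheorem}{2}[detailed version]\label{T2}
There is $\mu_0=\mu_0(a,M,l)$ with the following properties.
\begin{enumerate}
\item[(i)] If there is no amplifying orbit, the black hole is mode stable at every mass $\mu\ge\mu_0$.
\item[(ii)] If there is an amplifying orbit, then for every $\mu\ge\mu_0$ there is a mode with $\Im\omega>0$. More precisely, each non-circular amplifying orbit $(E,L)$ gives, as $\mu\to\infty$, modes with
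\[
m=\lfloor\mu L\rfloor,\qquad \Re\omega=\mu E+O(1),\qquad \Im\omega=e^{-2\mu\Sin+o(\mu)} .
\]
\end{enumerate}
\end{customTheorem}

\begin{customTheorem}{3}\label{T3}
The black hole is mode stable at mass $\mu$ in each of the following cases.
\begin{enumerate}
\item[(i)] $\mu^2\le3\Lambda$.
\item[(ii)] $r_c+r_-\le\frac52r_+$, and $\mu$ is arbitrary.
\item[(iii)] $|a|\le0.9M$ and $a^6\le\Lambda M^8$, and $\mu$ is arbitrary.
\end{enumerate}
\end{customTheorem}

\begin{proof}
The stability statements are proved in Section~\ref{sec:stab}. Theorem~\ref{T2}(ii), which also gives the implication (i)$\Rightarrow$(ii) of Theorem~\ref{T1}, is proved in Section~\ref{sec:grow}.
\end{proof}

\begin{customCorollary}{1}\label{C1}
In each of the stable cases above with $\mu>0$, solutions of~\eqref{KG} which are smooth across the future horizons decay exponentially on $r_+\le r\le r_c$, together with all their derivatives.
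\end{customCorollary}

\begin{customCorollary}{2}\label{C2}
Fix $0<|a|<M$. For all sufficiently small $\Lambda>0$ there is an amplifying orbit. On such a black hole the hypothesis \emph{(MS)} of~\cite{M1} fails for all large masses.
\end{customCorollary}

\begin{proof}
See Section~\ref{sec:cor}.
\end{proof}

\section{The fixed frequency ode result}\label{sec:ode}

In Sections~\ref{sec:ode}--\ref{sec:mon}, the pair $(\omega,m)$ is superradiant and $\lambda\ge\lambda_0$ is a free real parameter, not necessarily an eigenvalue. Our aim is the following.

\begin{theorem}\label{thm:ode}
Assume that $y\le\frac25$ and there is no amplifying orbit, or assume the hypotheses of Theorem~\ref{T2}(i) or of Theorem~\ref{T3}. Then~\eqref{rad} has no outgoing solution with $\lambda\ge\lambda_0+k$.
\end{theorem}

\begin{proof}
See Section~\ref{sec:odeproof}.
\end{proof}

\subsection{The roots of $Q$}

We write $h_j=|r-r_j|^{-1}$. Then $D'=-\sum h_j^2$. On $(r_+,r_c)$ we have $D=h_n+h_-+h_+-h_c$ and $h_n\le h_c$.

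\begin{lemma}\label{lem:left}
The polynomial $Q$ has exactly one root $\rho_3$ in $(r_+,s]$. It is simple, and $\mathcal E\le0$ on $(r_+,\rho_3)$.
\end{lemma}

\begin{proof}
First take $K^2$ in place of $Q$. On $(r_+,s)$ we then have $P=\frac2{r+s}-\frac2{s-r}<0$ and $P'\le-2h_c^2$. Hence
\[
\mathcal E\le P'+h_c|P|-\tfrac12P^2\le P'+\tfrac12h_c^2<0 .
\]
Since $\frac2{r+s}\le h_-$, we also have $-G\ge h_n+h_+$, and so $G'\le h_n^2+2h_+^2\le2G^2$. Now apply Lemma~\ref{lem:sub} with $f=\lambda+\mu^2r^2$. Finally, $Q/\Delta=K^2/\Delta-f$ has negative derivative, tends to $+\infty$ at $r_+$, and is negative at $s$.
\end{proof}

We have $Q>0$ wherever $\Delta\le0$. Also $Q(0)=-a^2(\lambda-\lambda_0)\le0$ and $Q'(0)=2M\lambda>0$. Let $(\rho_1,\rho_2)$ be the component of $\{Q<0\}$ containing small negative $r$, and let $(\rho_3,\rho_4)$ be the component containing $s$. Then
\[
r_n<\rho_1<0\le\rho_2<r_-<r_+<\rho_3<s<\rho_4<r_c ,
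\]
and $\rho_2=0$ when $\lambda=\lambda_0$. For $\mu>0$ the sextic $Q$ has no $r^5$ term, so
\begin{equation}\label{factor}
Q=\mu^2N(r)\prod_{j=1}^4(r-\rho_j),\qquad N=(r-c)^2+d^2,\qquad -\rho_1=\rho_2+\rho_3+\rho_4+2c .
\end{equation}
Here $c$ and $d^2$ are real, and we take $d>0$ if $d^2>0$. The factor $N$ is positive wherever $\Delta\le0$. So if its roots are real, they both lie in $(r_n,r_-)$ or, by Lemma~\ref{lem:left}, both lie in $[\rho_4,r_c)$.

We write $b_j=|r-\rho_j|^{-1}$ and $n=N'/N$. For $\mu=0$ the polynomial $Q$ is a quartic, and we set $n=0$.

\subsection{The non-exceptional frequencies}

Consider the inequalities
\begin{equation}\label{good}
b_2+n\ge0,\qquad n'-b_2^2-\tfrac12(b_2+n)^2\le b_4^2-h_-^2\qquad\text{on }(\rho_4,r_c).
\end{equation}
They hold if $\mu=0$, or if $N$ has its roots in $(r_n,r_-)$, since then $n\ge0\ge n'$.

\begin{definition}
For given $(\omega,m,\mu)$, we call $\lambda$ \emph{exceptional} if $\mu>0$ and either the roots of $N$ lie in $[\rho_4,r_c)$, or they are non-real and~\eqref{good} fails.
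\end{definition}

\begin{proposition}\label{prop:good}
If~\eqref{rad} has an outgoing solution at $\lambda$, then every $\lambda'\in[\lambda_0,\lambda]$ is exceptional.
\end{proposition}

\begin{proof}
Suppose that $\lambda'$ is not exceptional. We first work at $\lambda'$, on $(\rho_4,r_c)$, where $Q>0$. Write $P=b_3+b_4+\tilde P$, so that $\tilde P=b_1+b_2+n\ge0$. We have
\[
D\le(b_3+b_4)-(b_4-h_-),\qquad P\ge b_4+h_-,\qquad P'\le\tilde P'-\tfrac12(b_3+b_4)^2 .
\]
Inserting these in~\eqref{E} gives
\begin{equation}\label{Eright}
\mathcal E\le\tilde P'-\tfrac12\tilde P^2-(b_4^2-h_-^2),
\end{equation}
and this is nonpositive by~\eqref{good}. Since $b_1\ge h_n$, $b_3\ge h_+$ and $b_4\ge h_-$, we also obtain from~\eqref{good}
\[
G\ge h_c+b_2+n>0,\qquad G'\le h_c^2+n'-b_2^2-(b_4^2-h_-^2)\le G^2 .
\]
In particular $Q/\Delta$ increases. So at $\lambda$, too, the set $\{Q\le0\}\cap(r_+,r_c)$ is a single interval $[\rho_3,\rho_4]$. To its right we have $\mathcal E\le0$, by Lemma~\ref{lem:sub} with $f=\lambda-\lambda'$. To its left we have $\mathcal E\le0$ by Lemma~\ref{lem:left}.

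An outgoing solution is a Frobenius solution at both ends. Lemma~\ref{lem:cur}(c) gives $Y(\rho_3)\ge0\ge Y(\rho_4)$, which contradicts Lemma~\ref{lem:cur}(a).
\end{proof}

\section{The exceptional frequencies}

\subsection{The location of the roots}

\begin{lemma}\label{lem:loc}
If $\lambda$ is exceptional, then
\begin{equation}\label{loc}
c>\tfrac34\rho_4,\qquad d^2<\tfrac32c^2,\qquad r_c>2c,\qquad |r_n|>\rho_3+\tfrac52\rho_4 .
\end{equation}
If in addition $c<\rho_4$, then
\begin{equation}\label{corner}
d>\rho_4-c,\qquad \rho_4-r_-<\tfrac1{30}(4c-3\rho_4).
\end{equation}
\end{lemma}

\begin{proof}
The last two inequalities of~\eqref{loc} follow from the first, from $|r_n|>|\rho_1|$, and from~\eqref{vieta} and~\eqref{factor}. If the roots of $N$ are real, then $c\ge\rho_4$ and there is nothing more to prove. Otherwise let~\eqref{good} fail at $r$. Put $\tilde r=r-\rho_2$, $\tilde c=c-\rho_2$ and $z=r-c$.

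If $b_2+n<0$, then $n<0$, so $c>r>\rho_4$. Also $3\tilde r^2-4\tilde c\tilde r+\tilde c^2+d^2<0$, so $d^2<\tilde c^2/3$.

Suppose that the second inequality fails. Its right side is positive and $n'=2/N-n^2$. Multiplying by $N^2$, we find
\[
\tfrac32(N/\tilde r)^2-2\tilde c\,(N/\tilde r)+6z^2<0 .
\]
This forces $|z|<\tilde c/3$, and hence $\rho_4<r<\frac43c$. It also gives $N/\tilde r<\frac43\tilde c-3z^2/\tilde c$. Therefore
\[
d^2\le N<(\tilde c+z)\big(\tfrac43\tilde c-3z^2/\tilde c\big)\le\tfrac{40}{27}\tilde c^2<\tfrac32c^2 .
\]
Now let $c<\rho_4$, so that $z>r-\rho_4$ and $z>\rho_4-c$. From $n'>0$ we get $d>z$. Moreover
\[
b_4^2-h_-^2<n'-\tfrac12n^2=\frac nz-\frac32n^2\le\frac1{6z^2}\le\frac{b_4^2}6 .
\]
Thus $\rho_4-r_-<(\sqrt{6/5}-1)(r-\rho_4)<\frac1{10}(\frac43c-\rho_4)$.
\end{proof}

For exceptional $\lambda$, put $p=\rho_3+\rho_4$, $\varpi=\rho_3\rho_4$ and $\zeta=c^2+d^2$. Then $p\le\frac83c$ and $0<\zeta\le\frac52c^2$. The elementary symmetric functions of $\rho_3,\rho_4$ and the two roots of $N$ are
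\[
e_1=p+2c,\qquad e_2=\varpi+\zeta+2cp,\qquad e_3=2c\varpi+p\zeta,\qquad e_4=\varpi\zeta .
\]
They satisfy
\begin{equation}\label{beta}
\beta:=e_1e_2-e_3=p\varpi+2c(\zeta+pe_1)\ge e_3 .
\end{equation}
Let $\chi=-\rho_1\rho_2=\rho_2(\rho_2+e_1)\ge0$ and
\[
B(\lambda):=-\tfrac12Q''(0)=k^2+\mu^2a^2+\alpha(\lambda-\lambda_0).
\]
Comparing the coefficients of $r^3$, $r^2$ and $r$ in~\eqref{factor}, we obtain
\begin{equation}\label{coef}
2M=\beta+\chi e_1,\qquad \frac{B(\lambda)}{\mu^2}=e_1e_3-e_4+\chi e_2,\qquad \frac{2M\lambda}{\mu^2}=e_1e_4+\chi e_3 .
\end{equation}

\subsection{Lower bounds for the mass and the frequency}

\begin{lemma}\label{lem:mass}
If some $\lambda\ge\lambda_0+k$ is exceptional, then $\mu>3$.
\end{lemma}

\begin{proof}
By~\eqref{coef} and $2M\le p$,
\[
\frac{\lambda}{\mu^2}\le\frac{p(e_1e_4+\chi e_3)}{(\beta+\chi e_1)^2}\le\frac{pe_1e_4}{\beta^2}+\frac{pe_3}{4e_1\beta}.
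\]
The right side is homogeneous of degree zero in the roots, so we may set $c=1$ in it. Using $\varpi\le p^2/4$, $\beta\ge2(\zeta+pe_1)$, $\zeta\le\frac52$ and $p\le\frac83$, we bound it by
\[
\frac{5p^2}{32(p^2+2p+5)}+\frac{p^2(p+5)}{16(p+2)(p^2+2p+\frac52)}\le0.064+0.05 .
\]
Lemma~\ref{lem:ang} gives $\lambda>1.11$, so $\mu^2>9$.
\end{proof}

\begin{lemma}\label{lem:num}
Let $\lambda_0$ be exceptional and $\mu>3$. Then $\omega^2\ge\frac3{28}\mu^2r_c|r_n|$ and $B(\lambda_0)\le\frac{37}9k^2$. If $y\le\frac25$, then also, with $\rho_4$ taken at $\lambda_0$,
\begin{equation}\label{num}
B(\lambda_0)\le\tfrac65k^2,\qquad s^3\le\tfrac94yr_+^2\rho_4,\qquad \kappa_+\le\kappa_c,\qquad \kappa_n\ge\tfrac12,\qquad \kappa_-\ge\sqrt y .
\end{equation}
\end{lemma}

\begin{proof}
Let $r=\rho_4$. From $Q(r)=0$ and $s>r_+$ we get $\omega^2\ge\gamma\mu^2r_c|r_n|$, where
\[
\gamma=\frac{r^2(r-r_-)}{(r-r_+)(r+r_+)^2}\cdot\Big(1-\frac r{r_c}\cdot\frac{r+r_++r_-}{r_c+r_++r_-}\Big).
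\]
Since $r_c>\frac32r$, the two factors are at least $\frac14$ and $\frac37$. By~\eqref{vieta} we have $k^2\ge\omega^2r_+^2(2+1/y)$ and $\mu^2a^2\le\omega^2yr_+^2/\gamma$. Hence
\begin{equation}\label{Bk}
\frac{B(\lambda_0)}{k^2}\le1+\frac{y^2}{\gamma(1+2y)} .
\end{equation}
This proves the first two claims.

Now let $y\le\frac25$. By~\eqref{loc},
\begin{equation}\label{sizes}
r_c\ge2.1\rho_4,\qquad |r_n|\ge2.5\rho_4,\qquad |r_n|\ge3.5r_+,\qquad r_c\ge0.6|r_n| .
\end{equation}
The second factor of $\gamma$ is then at least $\frac23$. So is the first, because $t^3-3.2t^2+2t+2>0$ for $t=r/r_+\ge1$. Thus $\gamma\ge\frac49$, and~\eqref{Bk} gives $B(\lambda_0)\le\frac65k^2$.

At $\lambda_0$ we have $\chi=0$. Since $\zeta\le2ce_1$, we have $e_1\zeta\le\beta$, and~\eqref{coef} gives $\lambda_0\le\mu^2\rho_3\rho_4\le\mu^2s\rho_4$. On the other hand $\lambda_0=\omega^2s^4/a^2\ge\frac49\mu^2s^4/(yr_+^2)$. This proves the bound on $s^3$.

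It follows that $s^2-r_+^2\le0.385s^3/r_+\le0.166r_+r_c$. Also $r_c^2-s^2\ge0.77r_c^2$. Therefore
\[
\frac{\kappa_+}{\kappa_c}=\frac{s^2-r_+^2}{r_c^2-s^2}\cdot\frac{(r_c-r_-)(r_c+|r_n|)}{(r_+-r_-)(r_++|r_n|)}\le\frac{0.166\cdot2}{0.77\cdot0.6}<1 .
\]
Next, by~\eqref{sizes},
\[
\kappa_n\ge\frac{2\mu}3\cdot\frac{\sqrt{r_c|r_n|}}{r_c+|r_n|}\cdot\frac{r_n^2-s^2}{(|r_n|+r_+)(|r_n|+r_-)}\ge2\cdot0.48\cdot\frac{0.84}{1.44}>\frac12 .
\]
Finally, $|K(r_-)|\ge a(r_+^2-r_-^2)/(r_+^2+a^2)\ge a(r_+-r_-)/r_+$ and $|\Delta'(r_-)|\le(r_+-r_-)r_c|r_n|$. So $\kappa_-\ge a/(r_+r_c|r_n|)\ge\sqrt y$.
\end{proof}

\subsection{The barrier around $r=0$}

Define
\[
S_0(\lambda)=\int_{\rho_1}^{\rho_2}\frac{\sqrt{-Q}}{\Delta}\,dr,\qquad \sigma=S_0(\lambda_0+k)-S_0(\lambda_0).
\]
The function $S_0$ is increasing. The number $\sigma$ is the gain in action which comes from Lemma~\ref{lem:ang}.

\begin{lemma}\label{lem:gain}
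Let every $\lambda\in[\lambda_0,\lambda_0+k]$ be exceptional, and put $b=B(\lambda_0)/k^2$. Then
\[
\sigma\ge\frac{I}{\sqrt{b+1/k}+\sqrt b}\qquad\text{with } I=2\sqrt2 .
\]
If $Z:=\rho_4/(2.7\rho_3)$, taken at $\lambda_0$, is at least $3$, the same holds with $I=\log(3Z)$.
\end{lemma}

\begin{proof}
We have $\frac{d}{d\lambda}S_0=\frac12\int_{\rho_1}^{\rho_2}(-Q)^{-1/2}dr$ and $B(\lambda)\le B(\lambda_0)+\lambda-\lambda_0$. So it suffices to show that
\begin{equation}\label{period}
\sqrt{B(\lambda)}\int_{\rho_1}^{\rho_2}\frac{dr}{\sqrt{-Q}}\ge I\qquad\text{for }\lambda\in[\lambda_0,\lambda_0+k].
\end{equation}

Put $R=\rho_2-\rho_1=e_1+2\rho_2$ and $v=c/\zeta$. By~\eqref{loc}, $\frac74p\le R\le\frac{22}3c$ and $R\ge\frac52\rho_4$. For $r=\rho_2-t$ with $0\le t\le R$,
\[
-Q\le\mu^2e_4\,t(R-t)\Big(1+\frac t{\rho_3}\Big)\Big(1+\frac t{\rho_4}\Big)\Big(1+vt\Big(2+\frac tc\Big)\Big).
\]
Substitute $\tau=t/(1-t/R)$. Since $R\le\frac{22}3c$, we have $(2+t/c)(1-t/R)\le3$, so the last factor is at most $1+3v\tau$. By~\eqref{beta} and~\eqref{coef},
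\[
B(\lambda)\ge\mu^2(Re_3-e_4)=\mu^2Re_4\Sigma,\qquad \Sigma:=\frac1{\rho_3}+\frac1{\rho_4}+2v-\frac1R .
\]
With $w_j=1/\rho_j+1/R$, the left side of~\eqref{period} is therefore at least
\begin{equation}\label{period2}
\sqrt\Sigma\int_0^\infty\frac{d\tau}{\sqrt{\tau(1+w_3\tau)(1+w_4\tau)(1+3v\tau)}} .
\end{equation}
From $1/\rho_3+1/\rho_4\ge4/p\ge7/R$ we get $w_3+w_4+3v\le\frac32\Sigma$. By the inequality of arithmetic and geometric means, \eqref{period2} is at least
\[
\sqrt\Sigma\int_0^\infty\tau^{-1/2}(1+\Sigma\tau/2)^{-3/2}d\tau=2\sqrt2 .
\]

For the second bound, note that $v\le4/(3\rho_4)$, whether the roots of $N$ are real or not. The ratio $\rho_4/\rho_3$ increases with $\lambda$. Hence $\frac12(w_4+3v)\le2.7/\rho_4\le w_3/Z$. Since also $\Sigma\ge w_3$, the expression~\eqref{period2} is at least
\[
\int_0^\infty\frac{d\tau}{(1+\tau/Z)\sqrt{\tau(1+\tau)}}=\frac{2\operatorname{arcosh}\sqrt Z}{\sqrt{1-1/Z}}\ge\log(4Z-3)\ge\log(3Z).\qedhere
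\]
\end{proof}

\begin{lemma}\label{lem:int}
Let $\lambda$ be exceptional. Then $\mathcal E\le0$ on $(r_n,\rho_1)$. If $y\le\frac25$, then also $\mathcal E\le0$ on $(\rho_2,r_-)$.
\end{lemma}

\begin{proof}
For $r\le\frac12\rho_4$ we have $n'\le\frac14(c-r)^{-2}\le b_4^2$. On $(r_n,\rho_1)$ we have $P<0$ and $h_c\le h_n$, so $-D\le h_-+h_+\le b_1+b_2$. Hence
\[
\mathcal E\le P'+(b_1+b_2)|P|-\tfrac12P^2\le P'+\tfrac12(b_1+b_2)^2\le n'-b_4^2\le0 .
\]

Let $y\le\frac25$. On $(\rho_2,r_-)$ we have $P'\le0$ and $D\le0$. It thus suffices to show $P(r_-)\ge0$, which gives $P\ge0$ on the interval. Using $\lambda\ge\omega^2s^4/a^2$, $s\ge r_+$ and~\eqref{vieta}, we find
\[
\frac{r_-Q'(r_-)}{\omega^2s^4}\ge\frac{r_-|\Delta'(r_-)|}{a^2}-\frac{4r_-^2(s^2-r_-^2)}{s^4}
\ge(1-y)\Big(1-\frac{y(1+2y)r_+^2}{r_c|r_n|}-4y^2(1+y)\Big).
\]
By~\eqref{loc}, $r_c|r_n|\ge2.1\cdot3.5\,r_+^2$. So the last bracket is at least $1-0.098-0.896>0$.
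\end{proof}

\section{The monodromy identity and the proof of Theorem~\ref{thm:ode}}\label{sec:mon}

\subsection{The classical identity}

\begin{proposition}\label{prop:cl}
Let $\lambda_0$ be exceptional, and put $\Phi=\pi(\mu-2\kappa_c)-S_0(\lambda_0)$. If the roots of $N$ are real, then $(\omega,m)/\mu$ is a superradiant bound orbit and $\Phi=\mu(\Sout-\Sin)$. Otherwise $\Phi<0$. In particular, $\Phi\le0$ if there is no amplifying orbit.
\end{proposition}

\begin{proof}
Take the branch $\sqrt Q\sim\mu r^3$ in the upper half plane. We integrate $\sqrt Q/\Delta$ along the real axis, passing above the poles, close the contour by a large semicircle, and take imaginary parts.

\emph{Real roots.} The residues at $r_n,r_-,r_+,r_c$ are $-\kappa_n,-\kappa_-,\kappa_+,-\kappa_c$. By~\eqref{sum}, the poles contribute $2\pi\kappa_c$. The semicircle contributes $-\pi\mu$. The three intervals where $Q<0$ contribute $S_0-\mu\Sin+\mu\Sout$. The total vanishes, which is the claim.

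\emph{Non-real roots with $c\ge\rho_4$.} Slit the half plane along $[c,c+id]$. The same computation gives
\[
\Phi=-\int_{\rho_3}^{\rho_4}\frac{\sqrt{-Q}}\Delta\,dr-2\int_0^d\sqrt{d^2-t^2}\;\Re f(c+it)\,dt,\qquad f=\frac\mu\Delta\prod_{j=1}^4(r-\rho_j)^{1/2},
\]
with principal square roots. Let $\phi(z)=\arg(c+it-z)$. For real $z\le c$, this is increasing in $z$, with values in $(0,\frac\pi2]$. Put $\phi_c=\arctan(t/(r_c-c))$. Since $r_c>2c$, we have $\phi(r_n)\le\phi_c\le\phi(r_+)$. Now
\[
\arg f=\tfrac12\sum_{j=1}^4\phi(\rho_j)-\phi(r_n)-\phi(r_-)-\phi(r_+)+\phi_c .
\]
The ordering of the roots gives $-\phi(r_-)\le\arg f\le\frac\pi2-\phi(r_n)$. So $\Re f>0$ and $\Phi<0$.

\emph{Non-real roots with $c<\rho_4$.} We show that $2\kappa_c\ge\mu$. We have
\[
\Big(\frac{2\kappa_c}\mu\Big)^2=\frac{4r_c(r_c+e_1)}{(2r_c+r_++r_-)^2}\cdot\frac{(r_c-\rho_3)(r_c-\rho_4)N(r_c)}{(r_c-r_+)^2(r_c-r_-)^2}.
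\]
By homogeneity, set $\rho_4=1$ and $r_c=1+t$. Then $t>2c-1>\frac12$. Put $z=\min\{1,1/t\}$. Since $e_1\ge r_++r_-+\frac32$, the first factor is at least $1+\frac{3t+1}{2(t+2)^2}\ge1+\frac z5$. By~\eqref{corner}, $1-r_-\le tz/30$, so the second factor is at least $(1+\frac z{30})^{-4}$. The product is at least $1$.
\end{proof}

\begin{remark}
It suffices to test the one-parameter family of circular orbits. Indeed, fix $(\omega,m)$ and increase $\mu$, starting from an amplifying orbit. The interval $[\rho_4,\rho_5]$ shrinks to a point. Meanwhile $\partial_\mu\Phi=\pi-\mu\int_{\rho_1}^0r^2(-Q)^{-1/2}dr$ is positive, because $-Q>\mu^2r^4|r|(r-\rho_1)$ on $(\rho_1,0)$.
\end{remark}

\subsection{The exact identity}

Let $v,w$ be solutions of~\eqref{rad} on a real interval without roots of $\Delta$, and suppose that $v'/v$ and $w'/w$ lie in the upper half plane. The equation moves these two points by real M\"obius maps. So their hyperbolic distance $\operatorname{dist}(v,w)$ does not depend on $r$.

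Let $\mu>\frac32$ and $\nu=\sqrt{\mu^2-9/4}$. The point $r=\infty$ is regular singular, with exponents $-\frac32\pm i\nu$. We consider the solutions
\begin{align*}
v_n&\sim(r-r_n)^{i\kappa_n},& v_-&\sim(r_--r)^{-i\kappa_-}&&\text{on }(r_n,r_-),\\
v_c&\sim(r-r_c)^{i\kappa_c},& v_\infty&\sim r^{-3/2+i\nu}&&\text{on }(r_c,\infty).
\end{align*}
Put $\ell_0=\operatorname{dist}(v_n,v_-)$, $\ell_\infty=\operatorname{dist}(v_c,v_\infty)$, $A_j=2\pi\kappa_j$ and $\delta=A_+-A_c$.

\begin{proposition}\label{prop:mon}
If~\eqref{rad} has an outgoing solution, then
\begin{equation}\label{mon}
\begin{split}
\sinh A_n\sinh A_-\cosh\ell_0={}&\cosh A_n\cosh A_-+\cosh(2\pi\nu)\cosh\delta\\
&+\sinh(2\pi\nu)\sinh\delta\cosh\ell_\infty .
\end{split}
\end{equation}
\end{proposition}

\begin{proof}
We identify all local solution spaces by continuation through the upper half plane. For $v$ as above, let $\iota_v$ be the linear map with $v\mapsto v$ and $\bar v\mapsto-\bar v$, where the conjugate is taken on the interval of definition of $v$. On Cauchy data, with $z=v'/v$,
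\[
\iota_v=\frac1{i\Im z}\begin{pmatrix}-\Re z&1\\-|z|^2&\Re z\end{pmatrix}.
\]
Hence $\Tr\iota_v=0$ and $\frac12\Tr(\iota_v\iota_w)=\cosh\operatorname{dist}(v,w)$.

Let $\mathsf M_j$ be the counterclockwise monodromy around $r_j$, and let $\mathsf M$ be that along a large circle. The local exponents give
\[
\mathsf M_n=\exp(-A_n\iota_{v_n}),\qquad \mathsf M_-=\exp(A_-\iota_{v_-}),\qquad \mathsf M=-\exp(-2\pi\nu\,\iota_{v_\infty}).
\]
The outgoing solution $u$ behaves like $(r-r_+)^{i\kappa_+}$ at $r_+$ and like $(r_c-r)^{-i\kappa_c}$ at $r_c$. So $u$ and $\bar u$ are eigenvectors of both $\mathsf M_+$ and $\mathsf M_c$. They continue to multiples of $\bar v_c$ and $v_c$ respectively. Therefore
\[
\mathsf M_+\mathsf M_c=\mathsf M_c\mathsf M_+=\exp(\delta\,\iota_{v_c}).
\]
Since $\mathsf M$ is the ordered product of the four $\mathsf M_j$, we have $\Tr(\mathsf M_n\mathsf M_-)=\Tr\big(\mathsf M(\mathsf M_+\mathsf M_c)^{-1}\big)$. Expanding with $\exp(A\iota)=\cosh A+\iota\sinh A$ gives~\eqref{mon}.
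\end{proof}

\subsection{The proof of Theorem~\ref{thm:ode}}\label{sec:odeproof}

Suppose that there is an outgoing solution with $\lambda\ge\lambda_0+k$. By Proposition~\ref{prop:good}, all of $[\lambda_0,\lambda]$ is exceptional. By Lemma~\ref{lem:mass}, $\mu>3$.

\subsubsection{The cases of Theorem~\ref{T3}}\label{sec:T3}

Case (i) contradicts $\mu>3$. Case (ii) contradicts $|r_n|>\frac72r_+$, see~\eqref{loc}.

Let $a\le0.9M$ and $r_K=M+\sqrt{M^2-a^2}\ge1.435M$. The interval $[a^2/r_K,r_K]$ contains $M$, and $\Delta\le r^2-2Mr+a^2\le0$ on it. Also $r_+>M$, because $0<\Delta'(r_+)<2(r_+-M)$. So this interval lies in $[r_-,r_+]$, and $y\le a^2/r_K^2<\frac25$. This also verifies the first sentence of Theorem~\ref{T1}.

Now~\eqref{num} gives $\rho_4\ge4r_K^3/(9a^2)$, while~\eqref{loc}, \eqref{beta} and~\eqref{coef} give $2M\ge2cpe_1\ge\frac{15}4\rho_4^3$. Together these yield $a^6>4M^8$. Since $\Lambda=3$, this contradicts case (iii).

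\subsubsection{The case $y\le\frac25$}

From now on there is no amplifying orbit. Write $S=S_0(\lambda_0)$. By Proposition~\ref{prop:cl} and~\eqref{sum},
\begin{equation}\label{top}
-(A_n+A_-)\le2\pi\nu+\delta\le2\pi(\mu-2\kappa_c)+A_n+A_-\le A_n+A_-+2S .
\end{equation}

The signed hyperbolic distance of $v'/v$ from the imaginary axis is $\operatorname{arsinh}(Y/J)$. Evaluate it at $\rho_2$, using Lemmata~\ref{lem:cur} and~\ref{lem:int}. For $v_n$ it is at least $2S_0(\lambda)$. For $v_-$ it is at most $0$, since $y\le\frac25$. Hence
\begin{equation}\label{l0}
\ell_0\ge2S_0(\lambda)\ge2S+2\sigma .
\end{equation}

By~\eqref{num}, $\delta\le0$. So the last two terms of~\eqref{mon} add up to at most $\cosh(2\pi\nu+\delta)$, and by~\eqref{top} to at most $\cosh(A_n+A_-+2S)$. Divide~\eqref{mon} by $\cosh A_n\cosh A_-$, and put $T=\tanh A_n\tanh A_-$. We obtain $\frac12Te^{2S+2\sigma}\le1+(1+T)e^{2S}$, and therefore
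\begin{equation}\label{final}
T\,(e^{2\sigma}-2)\le4 .
\end{equation}

On the other hand, \eqref{num} gives $T\ge\tanh\pi\cdot\tanh(2\pi\sqrt y)$. Lemmata~\ref{lem:ang}, \ref{lem:num} and~\ref{lem:gain} give $\sigma\ge I/2.6$.

If $y\ge\frac1{64}$, then $T\ge0.65$, and $I=2\sqrt2$ gives $e^{2\sigma}\ge8.8$. This contradicts~\eqref{final}.

If $y<\frac1{64}$, then $T\ge5\sqrt y$. By~\eqref{num}, $\rho_4/\rho_3\ge4/(9y)$ at $\lambda_0$, so $3Z\ge0.49/y$. With $I=\log(3Z)$ we get $e^{2\sigma}\ge(0.49/y)^{3/4}>10$. Thus
\[
T(e^{2\sigma}-2)\ge4\sqrt y\,(0.49/y)^{3/4}>6,
\]
which again contradicts~\eqref{final}.

\subsubsection{Large masses in the full subextremal range}

Fix a black hole without amplifying orbits, and suppose that outgoing solutions exist along a sequence with $\mu\to\infty$. The inequalities~\eqref{top} still hold.

By Lemma~\ref{lem:loc} the roots of $Q$ are bounded, so we may assume that $Q/\mu^2$ converges. By Lemma~\ref{lem:num}, $\omega/\mu$ is bounded below, and $r_+<s<\frac23r_c$. Hence $|K|/\mu$ is bounded below at $r_n$, $r_-$ and $r_c$. In particular $k$, $A_n$ and $A_-$ tend to infinity, and $\rho_2$ stays away from $r_-$. Also $S\to\infty$, since $\rho_1<-r_+$. By~\eqref{loc} and~\eqref{corner}, the roots of $N$ stay away from $(-\infty,r_-]\cup[r_c,\infty)$.

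Thus $\rho_2$ is uniformly a simple root, and $\mathcal E<0$ on $(\rho_2,\rho_2+\epsilon]$ for some fixed $\epsilon>0$. On $[\rho_2+\epsilon,r_-)$ and on $(r_c,\infty)$, both $F_x$ and its total variation are $O(1/\mu)$. Near infinity this holds because $\mu F_x$ is uniformly smooth in $1/r$.

When $|F_x|\le1$, \eqref{H} gives $|Y|\le H$, and so $|H_x|\le|F_{xx}|H$. For $v=v_-$ on the first interval and $v=v_c$ on the second, we conclude that
\[
F\big(|v_x|^2+Q|v|^2\big)=(2+o(1))J,\qquad\text{that is,}\qquad \frac{v_x}{v\sqrt Q}=i+o(1).
\]
For $v_\infty$, this quotient tends to $(-\frac32+i\nu)/\mu=i+o(1)$ as $r\to\infty$. Hence $\ell_\infty\to0$.

For $v_-$, apply Lemma~\ref{lem:cur}(b) from $\rho_2+\epsilon$ towards $\rho_2$, with $Y_0$ an arbitrarily small negative multiple of $|J|$. This shows that~\eqref{l0} holds up to an error $o(1)$.

The last two terms of~\eqref{mon} add up to at most $\cosh\ell_\infty\cosh(2\pi\nu+\delta)$. Dividing~\eqref{mon} by $\frac18e^{A_n+A_-+2S}$ and using~\eqref{top}, we find $e^{2\sigma}\le4+o(1)$. But Lemmata~\ref{lem:num} and~\ref{lem:gain} give
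\[
\liminf\sigma\ge\sqrt{18/37}>0.697>\log2 .
\]
This contradiction completes the proof of Theorem~\ref{thm:ode}.\qed

\section{Proof of the stability statements in Theorems~\ref{T1}, \ref{T2} and~\ref{T3}}\label{sec:stab}

Real modes are excluded by Section~\ref{sec:SF}, Lemma~\ref{lem:ang} and Theorem~\ref{thm:ode}. To treat $\Im\omega>0$, we keep the black hole, the mass and $m$ fixed. For $\tau\ge0$, call $(\omega,\lambda)$ a \emph{$\tau$-mode} if $\Im\omega\ge0$, $\lambda$ is an eigenvalue of~\eqref{ang}, and~\eqref{rad} has an outgoing solution at $\lambda+\tau$.

\subsection{A bound for $\omega$}

If $\Im\omega>0$, then $u$ vanishes like a positive power at both horizons. For $\Psi=u\Theta$, integration by parts in $r$ and $\xi$ gives
\[
\int\Big(\frac{K^2}\Delta-\frac{(\Xi m-a\omega(1-\xi^2))^2}X\Big)|\Psi|^2-\int\Big(\Delta|\Psi_r|^2+X|\Psi_\xi|^2+(\mu^2\varrho^2+\tau)|\Psi|^2\Big)=0 .
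\]
This is a quadratic equation for $\omega$ with real coefficients. As $\Delta\le r^2+a^2$, its leading coefficient is at least $\int r^4|\Psi|^2/\Delta$. Its constant term is at most $a^2\Xi^2m^2\int|\Psi|^2/\Delta$. The product of its roots is $|\omega|^2$, so
\begin{equation}\label{ombound}
|\omega|\le a\Xi m/r_+^2 .
\end{equation}
This settles the case $am=0$. From now on $am>0$.

\subsection{A bound for $\lambda+\tau$}

For bounded $\omega$, the function $V-\Xi^2m^2/X$ is bounded. So the eigenvalues satisfy $|\Im\lambda|\le C$ and $\Re\lambda\ge-C$. We claim that $\Re\lambda+\tau$ is bounded above for $\tau$-modes with bounded $\omega$.

Otherwise, rescale near $r_+$ by $z=(\Re\lambda+\tau)(r-r_+)/\Delta'(r_+)$. Along a subsequence, the normalized Frobenius series of $u$ converges, locally uniformly in $z>0$ and with derivatives, to a multiple of the Bessel function $I_{2\varkappa}(2\sqrt z)$. Here $\varkappa=\lim(-iK(r_+)/\Delta'(r_+))$ and $\Re\varkappa\ge0$. So $Y>0$ at $z=z_0$, for a large fixed $z_0$. Likewise $Y<0$ at the corresponding point near $r_c$. If $z_0$ is large enough, then $\Re Q<0$ between these two points, and there $Y_x=|u_x|^2-\Re Q\,|u|^2>0$. This is a contradiction.

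\subsection{The homotopy in $\tau$}

Let $\mathcal A(\omega,\lambda)$ be the Wronskian of the normalized solutions of~\eqref{ang} which are regular at $\xi=1$ and at $\xi=-1$. Let $\mathcal W(\omega,\lambda)$ be the Wronskian of the normalized solutions of~\eqref{rad} which are outgoing at $r_+$ and at $r_c$. Both are holomorphic near $\{\Im\omega\ge0\}\times\mathbb C$. The $\tau$-modes are the zeros of
\[
\mathcal F_\tau(\omega,\lambda)=\big(\mathcal A(\omega,\lambda),\mathcal W(\omega,\lambda+\tau)\big).
\]

Let $\Omega=\{\Im\omega>0,\ |\omega|<C_1,\ |\lambda|<C_2\}$, with $C_1$ and then $C_2$ large. There are no zeros with real $\omega$ for any $\tau\ge0$, because Theorem~\ref{thm:ode} covers every $\lambda\ge\lambda_0+k$. By the two bounds above, all zeros lie in $\Omega$, and there are none for large $\tau$. Hence the Brouwer degree of $\mathcal F_0$ on $\Omega$ is zero.

The zero set of $\mathcal F_0$ is a compact analytic subset of $\Omega$, and is therefore finite. An isolated zero of a holomorphic map has positive local degree. So $\mathcal F_0$ has no zeros.\qed

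\section{Proof of Theorem~\ref{T2}(ii)}\label{sec:grow}

Let $(E,L)$ be amplifying. If it is circular, replace it by $(1+\epsilon)(E,L)$. This splits the double root of $\widehat Q$ into two real roots, and it preserves $\Sin<\Sout$ for small $\epsilon>0$. So we may assume that the roots $\rho_3<\rho_4<\rho_5<\rho_6$ of $\widehat Q$ are simple.

Let $m=\lfloor\mu L\rfloor$, and let $\omega$ range over $\mathcal I=[\mu E,\mu E+C_0]$, where $C_0$ is a large constant. A dot now denotes $\partial_\omega$. We write $c_0$ for small positive constants which are independent of $\mu$ and $C_0$.

\subsection{The angular eigenvalue}

Let $\lambda(\omega)$ be the lowest eigenvalue of~\eqref{ang}, with normalized eigenfunction $\Theta>0$. We have $k^2\xi^2\le V-\lambda_0\le C\mu^2\xi^2/(1-\xi^2)$ and $k\ge c_0\mu$. The trial function $(1-\xi^2)^\mu$ gives $\lambda=\lambda_0+O(\mu)$, and hence $\int\xi^2\Theta^2=O(1/\mu)$. Therefore
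\[
\dot\lambda=\int\dot V\Theta^2=-2a\sqrt{\lambda_0}+O(1)<0 .
\]

The potential $V$ is even and increasing in $|\xi|$. So $X\Theta_\xi=\int_0^\xi(V-\lambda)\Theta$, which vanishes at $0$ and $1$, is nonpositive in between. The second eigenfunction is odd. Write it as $f\Theta$. Since $\Theta$ decreases on $[0,1]$, the Cauchy--Schwarz inequality gives
\[
\int_0^1f^2\Theta^2\le\Big(\int_0^1\operatorname{artanh}\xi\,d\xi\Big)\int_0^1X\Theta^2f_\xi^2 .
\]
The first factor is $\log2$, so the spectral gap is at least $1$. As $\dot V=O(\mu)$, the eigenvalue extends holomorphically to the $c_0/\mu$-neighborhood $\mathcal U$ of $\mathcal I$, and changes there by $O(1)$ from its value at the nearest real point.

We set $\lambda=\lambda(\omega)$ in~\eqref{rad}. Then $Q=\mu^2\widehat Q+O(\mu)$ for $\omega\in\mathcal U$. For $\omega\in\mathcal I$ we have $\dot Q=O(\mu)$, and
\begin{equation}\label{Qdot}
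\dot Q=2K(r^2+a^2)-\Delta\dot\lambda\ge c_0\mu\qquad\text{in a fixed neighborhood of }[\rho_4,\rho_5].
\end{equation}

\subsection{The size of the radial solutions}

Put $\|u\|^2=|u|^2+|u_x|^2/\mu^2$ and $\mathfrak d(r,r')=\big|\int_r^{r'}\max\{-\widehat Q,0\}^{1/2}\Delta^{-1}dr\big|$. For $h=\max\{|\widehat Q|,\epsilon\}$, the logarithmic $x$-derivative of $|u_x|^2+\mu^2h|u|^2$ is bounded in absolute value by
\[
\frac{|\mu^2h-Q|}{\mu\sqrt h}+\frac{|h_x|}h .
\]
Integrating, and letting $\epsilon\to0$ after $\mu\to\infty$, we obtain
\begin{equation}\label{agmon}
\|u\|(r')\le\|u\|(r)\,e^{\mu\mathfrak d(r,r')+o(\mu)} .
\end{equation}
This holds for all solutions, all $\omega\in\mathcal U$, and all $r,r'$ with $|x|=O(\log\mu)$.

Let $u_+\sim e^{-iK(r_+)x}$ and $u_c\sim e^{iK(r_c)x}$ be the solutions which are outgoing at $r_+$ and at $r_c$. By their Volterra equations, these approximations hold with relative error $o(1)$ within distance $\mu^{-3}$ of the respective horizon. For real $\omega$, both fluxes $J$ are positive and comparable to $\mu$. Fix $r_0\in(\rho_4,\rho_5)$. We claim that for $\omega\in\mathcal I$
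\begin{equation}\label{size}
\|u_+\|(r_0)=e^{\mu\Sin+o(\mu)},\qquad \|u_c\|(r_0)=e^{\mu\Sout+o(\mu)},
\end{equation}
and that the upper bounds hold on $\mathcal U$.

The upper bounds follow from~\eqref{agmon}. For the lower bounds, note that $\mathcal E\le0$ between each horizon and the nearest root of $Q$ in $(r_+,r_c)$. Near $r_+$ this is Lemma~\ref{lem:left}. Near $r_c$ it is the computation~\eqref{Eright}, made with the two largest roots of $Q$, where $\tilde P'<0$ because all roots are real. By Lemma~\ref{lem:cur}, $u_+$ has $Y\ge J\sinh(2\mu\Sin+o(\mu))$ after crossing its barrier, and similarly for $u_c$. Together with~\eqref{agmon}, this proves~\eqref{size}.

\subsection{The matching}

For $j=+,c$, let $\Gamma_j$ be the value of $(u_x-i\mu u)/(u_x+i\mu u)$ at $r_0$ for $u=u_j$. Put $f=\log(\Gamma_c/\Gamma_+)$. We obtain a mode whenever $f\in2\pi i\mathbb Z$. For real $\omega$ we have $1-|\Gamma_j|^2=4\mu J/|u_x+i\mu u|^2$. So~\eqref{size} and $\Sin<\Sout$ give
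\begin{equation}\label{Ref}
\Re f=e^{-2\mu\Sin+o(\mu)}>0\qquad\text{on }\mathcal I .
\end{equation}
By~\eqref{size} and Cauchy's estimates, $f$ is holomorphic, with $|\ddot f|\le e^{o(\mu)}$, within some distance $e^{-o(\mu)}$ of $\mathcal I$.

We now compute $\dot f$ on $\mathcal I$. For $u=u_+$ we have $(u\dot u_x-u_x\dot u)_x=-\dot Qu^2$. At $\rho_3$ this Wronskian is $O(e^{o(\mu)})$, by~\eqref{agmon} and Cauchy's estimates. Hence
\[
\partial_\omega\log\Gamma_+=-2i\mu\,\frac{\int_{\rho_3}^{r_0}\dot Qu^2\Delta^{-1}dr+O(e^{o(\mu)})}{(u_x^2+\mu^2u^2)(r_0)} .
\]
After multiplication by a phase, write $u=v+iw$ with real solutions $v,w$, such that $(v,v_x/\mu)$ and $(w,w_x/\mu)$ are orthogonal at $r_0$ and the first vector is the longer. The product of their lengths is $J/\mu$. By~\eqref{agmon} and~\eqref{size}, we have $|vw|+w^2\le e^{o(\mu)}$ on $[\rho_3,r_0]$. Moreover, $v^2$ is exponentially smaller than $\|v\|^2(r_0)$ outside the neighborhood in~\eqref{Qdot}. Near $r_0$, where $Q$ is comparable to $\mu^2$, we have $\int v^2dr\ge c_0\|v\|^2(r_0)$.

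It follows that $\partial_\omega\log\Gamma_+=-i(1+o(1))n_+$, with $n_+$ real and $c_0\le n_+\le e^{o(\mu)}$. The same argument applies to $\Gamma_c$, with the opposite sign. Thus
\[
\dot f=i(1+o(1))\,n_0,\qquad c_0\le n_0\le e^{o(\mu)} .
\]

If $C_0$ is large, there is therefore $\omega_0\in\mathcal I$ with $\Im f(\omega_0)\in2\pi\mathbb Z$. By~\eqref{Ref} and Rouch\'e's theorem, the equation $f(\omega)=i\Im f(\omega_0)$ has a solution
\[
\omega=\omega_0+i\,\frac{\Re f(\omega_0)}{n_0}\,(1+o(1)).
\]
It satisfies $\Im\omega=e^{-2\mu\Sin+o(\mu)}>0$.\qed

\section{Proof of Corollaries~\ref{C1} and~\ref{C2}}\label{sec:cor}

\begin{proof}[Proof of Corollary~\ref{C1}]
We use the following result of Petersen--Vasy~\cite[Theorems 1.5 and 1.6]{PV}. Let $t^\star$ be a time function which is regular across the future horizons of a subextremal black hole. The quasinormal frequencies of~\eqref{KG} form a discrete set, and each has a finite dimensional space of smooth quasinormal modes. For small $\epsilon>0$, a forward solution with a smooth source of compact support in $t^\star$ is a finite sum of generalized quasinormal modes, up to a remainder in $e^{-\epsilon t^\star}H^j$ for every $j$.

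This applies to $\psi$ after a cut-off in time. The operator $\partial_\varphi$ and Carter's angular operator commute with each other and with $\varrho^2(\Box_g-\mu^2)$. So every nonzero space of quasinormal modes contains a joint eigenvector, and such a vector is a mode in our sense. By mode stability, all terms in the sum decay exponentially.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C2}]
For $l=\infty$ we have
\[
\widehat Q/r=(E^2-1)r^3+2Mr^2-\big(L^2+a^2(1-E^2)\big)r+2M(L-aE)^2 .
\]
Fix $L$ large, and choose $E>0$ with $1-E^2=M^2/(2L^2)$. Then $E(r^2+a^2)=aL$ at a point $s$ with $r_+<s<L^2/M$. The polynomial $\widehat Q$ is positive at $r_+$, negative at $s$, positive at $L^2/M$, and negative for large $r$. So $(E,L)$ is a superradiant bound orbit for all large finite $l$.

As $l\to\infty$, the action $\Sin$ stays bounded. By Fatou's lemma $\Sout\to\infty$, because the limiting integrand tends to $\sqrt{1-E^2}$ as $r\to\infty$. Hence the orbit is amplifying.

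Finally, (MS) implies energy decay by~\cite[Corollary 1.1]{M1}. This is incompatible with the growing modes of Theorem~\ref{T2}(ii).
\end{proof}

\end{document}
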